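\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[letterpaper,margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\sG}{\mathsf G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Determining scatterers from the modulus of the scattering map]{Determining potentials, obstacles and metrics from the modulus of the scattering map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A scattering experiment measures the differential cross section, which gives the modulus of the kernel of the scattering map but not its phase. We show that in dimension $n\ge3$ the cross section on any interval of energies determines, up to translation, every Dirichlet obstacle and every compactly supported potential with finite nonzero scattering length. One low energy suffices for obstacles, and it leaves at most two candidates for potentials. We also determine the metric and the potential together on a class of curved spaces with arbitrary trapping. No reference scatterer and no symmetry are used.
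\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The set up and the main results}

Jia \cite{JiaV} proved that the scattering map of a Schr\"odinger operator on a suitable curved space determines the potential. The proof reads the potential from a phase shift of order $1/k$ at momentum $k$. Scattering experiments record transition probabilities, so the phase of the scattering map is not directly available. We ask whether these probabilities alone determine the scatterer.

Let $n\geq 3$ and consider
\begin{equation}
P=D_t+H,\qquad H=\Delta_g+V,
\end{equation}
with time-independent coefficients, where $\Delta_g$ is the positive Laplacian. The underlying manifold $M$ is connected. It is the union of a compact set and a \emph{Euclidean region} $\{x\in\R^n:|x|>R\}$, on which $g$ is Euclidean and $V=0$. If $M$ has a boundary, it is smooth and carries the Dirichlet condition. We treat three kinds of scatterers.
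\begin{itemize}
\item A \emph{potential}: $M=\R^n$ is flat, and $V$ is real, bounded and compactly supported.
\item An \emph{obstacle}: $M=\R^n\setminus\Omega$ is flat and $V=0$, with $\Omega\ne\emptyset$ bounded, open and smooth.
\item A \emph{curved scatterer}: $M$ is arbitrary, $g$ and $V$ are smooth, and $V\ge0$.
\end{itemize}

A solution of $Pu=0$ in the continuous subspace behaves like $(4\pi it)^{-n/2}e^{i|x|^2/4t}f_\pm(x/2t)$ as $t\to\pm\infty$, and the scattering map is $S:f_-\mapsto f_+$. Since energy is conserved,
\begin{equation}
(Sf)(k\theta)=f(k\theta)+\int_{\Sp}T_k(\theta,\omega)f(k\omega)\,d\omega,\qquad k>0,\ \theta\in\Sp .
\end{equation}
Here $\Sp=\Sp^{n-1}$ carries the invariant probability measure. The \emph{differential cross section} at energy $k^2$ is a known multiple of $|T_k(\theta,\omega)|^2$. Translating the scatterer by $c\in\R^n$ multiplies $T_k$ by $e^{-ikc\cdot(\theta-\omega)}$, so the cross section can determine the scatterer only up to translation. Given two scatterers, we say that their \emph{cross sections agree at $k$} if
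\begin{equation}
|T^{(1)}_k(\theta,\omega)|=|T^{(2)}_k(\theta,\omega)|\qquad\text{for all }\theta,\omega\in\Sp.
\end{equation}

\begin{definition}
We say that \emph{zero is regular} for $H$ if $Hu=0$ has no nonzero solution tending to $0$ at infinity. There is then a unique solution of $Hu_0=0$ tending to $1$, and
\[
u_0=1-aG_0+O(|x|^{1-n}),
\]
where $G_0$ is the Newtonian kernel. We call $a$ the \emph{scattering length} (for $n=3$ the usual normalization is $a/4\pi$). We call $H$ \emph{non-degenerate} if zero is regular and $a\neq0$.
\end{definition}

If $V\ge0$, then zero is regular and $a=\int_M(|du_0|_g^2+Vu_0^2)$. So every obstacle and every nonzero potential $V\geq0$ is non-degenerate. For an arbitrary potential $V\neq 0$, the scattering length of $\lambda V$ is a meromorphic function $\lambda\int V-\lambda^2\int V\,(G_0*V)+\cdots$ that is not identically zero. Hence $\lambda V$ is non-degenerate for all real $\lambda$ outside a discrete set.

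\begin{thm}\label{thm:potential}
Let $V_1$ be a non-degenerate potential and let $V_2$ be any potential.
\begin{enumerate}
\item If the cross sections agree for all $k$ in some interval, then $V_2$ is a translate of $V_1$.
\item There is $k_0>0$, depending only on $V_1$, with the following property. Suppose that the cross sections agree at one $k\in(0,k_0)$. If $\Im T^{(1)}_k(\theta,\theta)$ and $\Im T^{(2)}_k(\theta,\theta)$ have the same sign for some $\theta$, then $V_2$ is a translate of $V_1$. The potentials $V_2$ that give the opposite sign at this $k$, if there are any, are translates of one another.
\end{enumerate}
\end{thm}

In three dimensions the condition $a\ne0$ can be weakened to one that fails only in infinite codimension.

\begin{thm}\label{thm:three}
Let $n=3$. Suppose that zero is regular for the potential $V_1$, and that its solution $u_0$ is not identically $1$ near infinity. If $V_2$ is any potential and the cross sections agree for all $k$ in some interval, then $V_2$ is a translate of $V_1$.
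\end{thm}

For obstacles there is no exceptional case and no sign ambiguity.

\begin{thm}\label{thm:obstacle}
There is $\delta_n>0$, depending only on $n$, with the following property. If the cross sections of two obstacles $\Omega_1,\Omega_2$ agree at one $k>0$ with $k\operatorname{diam}\Omega_1\le\delta_n$, then $\Omega_2$ is a translate of $\Omega_1$. The same conclusion holds if they agree for all $k$ in some interval.
\end{thm}

On curved spaces we assume that the metric creates no shortcuts:
\begin{equation}\label{eq:shortcut}
d_g(x,y)\ge|x-y|\qquad\text{for all $x,y$ in the Euclidean region.}
\end{equation}
This holds, for example, if $M\subset\R^n$ and $g$ is at least the Euclidean metric. It allows conjugate points and trapped geodesics, and it does not require a convex function.

\begin{thm}\label{thm:curved}
Let $(M_j,g_j,V_j)$, $j=1,2$, be curved scatterers. Suppose that $g_1$ satisfies \eqref{eq:shortcut}, and that $V_1\not\equiv0$ or $\partial M_1\ne\emptyset$. If the cross sections agree for all $k$ in some interval, then there is an isometry $\Psi:M_1\to M_2$, equal to a translation near infinity, with $V_1=V_2\circ\Psi$.
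\end{thm}

\begin{remark}
No smallness is assumed for $V_1$, and no bound is assumed for the size, the position or the coefficients of the second scatterer.
\end{remark}

\begin{remark}
Some cases remain open. We do not treat potentials with a zero energy resonance or eigenvalue, or those with $u_0=1$ near infinity. For $n\ge4$ we do not treat $a=0$. We do not know whether the second class in Theorem~\ref{thm:potential}(2) can occur. Our coefficients do not depend on time, so the theorems above do not contain those of \cite{JiaV,JiaG}.
\end{remark}

\subsection{Strategy of the proof}

The cross section cannot distinguish $T_k$ from $e^{i\chi(\theta)}T_k(\theta,\omega)e^{-i\chi(\omega)}$, for any real function $\chi$, or from $\overline{T_k}$. Both operations preserve the unitarity of $I+T_k$. We first show that at low energy there is no other ambiguity. We then use the differential equation to show that $\chi$ comes from a translation, and to exclude complex conjugation.

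Section~\ref{sec:amplitude} recalls the properties of the scattering amplitude that we need. At low energy the kernel of a non-degenerate scatterer is nearly constant, even for complex directions.

Section~\ref{sec:phase} recovers the phase. Hadamard's theorem shows that the unknown phase is close to that of a translation. Unitarity then determines its symmetric part at first order in the size of $T_k$, and its antisymmetric part, modulo $\chi(\theta)-\chi(\omega)$, at second order.

Section~\ref{sec:potential} treats potentials. Conjugation by $e^{i\chi}$ commutes with a change of the fundamental solution of the free equation. Passing to Faddeev's fundamental solutions gives triple products of $\widehat V$, and these determine $V$ up to translation. Complex conjugation is excluded by a positivity property of the second Born term.

In Sections~\ref{sec:obstacle} and \ref{sec:curved} we use that a zero of the analytic continuation of $e^{i\chi}$ yields a plane wave that is not scattered. No such wave exists for an obstacle. On a curved space, an energy identity based on \eqref{eq:shortcut} rules out enough of them.

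\subsection{Literature review}

When the phase is known, a compactly supported potential is determined at one energy \cite{Nov88,SU}, and so is an obstacle \cite[Theorem~5.1]{CK}. A compactly supported metric is determined at all energies by the boundary control method \cite{BK,KKL}. Time-dependent potentials and metrics are treated in \cite{JiaV,JiaG}, assuming that the metric is non-trapping and admits a convex function.

The problem without phase is classical; see \cite[Chapter~X]{CS}. For rotationally invariant scatterers, Newton \cite{Newton} and Martin \cite{Martin} regarded unitarity as a fixed point equation for the phase and solved it under a smallness condition. Crichton \cite{Crichton} found examples of non-uniqueness at a fixed energy, and Itzykson and Martin \cite{IM} studied such ambiguities by factoring entire functions. Section~\ref{sec:phase} builds on both the fixed point idea and the factorization idea. In those works the kernel is symmetric in $\theta,\omega$, so the antisymmetric part of the phase and the function $\chi$ do not appear.

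Without symmetry, the uniqueness theorems known to us use other data. Klibanov \cite{Klibanov} uses near field intensities, Novikov \cite{Nov16} adds known background potentials, and Xu, Zhang and Zhang \cite{XZZ} use superpositions of two plane waves. For obstacles, the recovery of the shape from the modulus of the far field was studied by Kress and Rundell \cite{KR}, who used one incident wave. Positive results cover small balls \cite{LZ} and strictly convex bodies at high frequency \cite{Majda}. We know of no earlier theorem determining a general obstacle, or a general non-radial potential, from the cross section alone.

Several further ingredients are borrowed. The passage from the physical amplitude to Faddeev's amplitude underlies \cite{Nov88}. Lemma~\ref{lem:triple} is a variant of the uniqueness theorem for triple correlations \cite{YI}. The sign property used in Section~\ref{sec:obstacle} is the one-sided accumulation of eigenphases \cite{EP}.

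\section{The scattering amplitude}\label{sec:amplitude}

\subsection{Basic properties}

Put $Q_k=\{\xi\in\C^n:\xi\cdot\xi=k^2\}$, $e_\xi(x)=e^{i\xi\cdot x}$ and $\C_+=\{\Im k>0\}$. Let $G_k$ be the outgoing fundamental solution of $\Delta-k^2$, and let $\mathcal R(k)=(H-k^2)^{-1}$ be the outgoing resolvent. Fix a smooth function $\varphi$, supported in the Euclidean region and equal to $1$ for $|x|\ge R+1$. For $\xi,\xi'\in Q_k$ define
\begin{equation}\label{eq:A}
u_{\xi'}=\varphi e_{\xi'}-\mathcal R(k)[\Delta,\varphi]e_{\xi'},\qquad
A(k;\xi,\xi')=-\int e_{-\xi}\,[\Delta,\varphi]u_{\xi'}\,dx .
\end{equation}
Near infinity $u_{\xi'}=e_{\xi'}-G_k*\varpi$, where $\varpi=-[\Delta,\varphi]u_{\xi'}$, and $A=\widehat\varpi(\xi)$. For a potential supported in a ball $B$, this becomes
\begin{equation}\label{eq:LS}
A(k;\xi,\xi')=\int_B e_{-\xi}\,(1+V\sG_k)^{-1}Ve_{\xi'}\,dx,
\end{equation}
where $\sG_k$ is convolution with $G_k$, acting on $L^2(B)$.

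We use the following standard facts \cite{CK,DZ,Yafaev}. The cut-off resolvent is holomorphic near every real $k\ne0$, and it is holomorphic in $\C_+$ if $V\geq0$. For $k>0$,
\begin{equation}\label{eq:T}
T_k(\theta,\omega)=-i\kappa_nk^{n-2}A(k;k\theta,k\omega),\qquad \kappa_n=\pi(2\pi)^{-n}|\Sp^{n-1}|,
\end{equation}
and $I+T_k$ is unitary. The amplitude satisfies reciprocity and a reality condition:
\begin{equation}\label{eq:sym}
A(k;\xi,\xi')=A(k;-\xi',-\xi),\qquad \overline{A(k;\xi,\xi')}=A(-\bar k;-\bar\xi,-\bar\xi').
\end{equation}
Finally, $\|\sG_k\|=O(1/k)$ as $k\to+\infty$.

Since $|T_k(\theta,\omega)|^2$ is real analytic in $k>0$, cross sections that agree on an interval agree for all $k>0$.

\begin{lmm}\label{lem:division}
Let $U$ be a nonempty open subset of $Q_k$, or let $U=k\Sp$ with $k\ne0$. Let $B'$ be a closed ball.
\begin{enumerate}
\item If a distribution $\varpi$ is supported in $B'$ and $\widehat\varpi=0$ on $U$, then $G_k*\varpi$ is supported in $B'$.
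\item Every solution of $(\Delta-k^2)v=0$ near $B'$ is a uniform limit on $B'$ of finite linear combinations of the $e_\xi$, $\xi\in U$.
\end{enumerate}
\end{lmm}

\begin{proof}
The polynomial $\xi\cdot\xi-k^2$ is irreducible because $n\ge3$, and an entire function vanishing on $U$ vanishes on $Q_k$. Hence in (1) we have $\varpi=(\Delta-k^2)\nu$ with $\nu$ supported in $B'$ \cite[Theorem~7.3.2]{Hor}, and $G_k*\varpi=\nu$. In the same way, a measure on $B'$ that annihilates the $e_\xi$, $\xi\in U$, has the form $(\Delta-k^2)\nu$. It therefore annihilates $v$, which proves (2).
\end{proof}

Part (1) is Rellich's lemma: if $A(k;k\theta,\xi')=0$ for all $\theta\in\Sp$, then $u_{\xi'}=e_{\xi'}$ in the Euclidean region.

\subsection{The amplitude at low energy}

Write $Q=Q_1$, and let $|\theta|\geq1$ be the Hermitian norm of $\theta\in Q$.

\begin{definition}
A holomorphic function $T$ on $Q\times Q$ is \emph{admissible} if
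\[
|T(\theta,\omega)|\le Ce^{C(|\theta|+|\omega|)}\ \text{ for some }C,\qquad T(\theta,\omega)=T(-\omega,-\theta),
\]
and $I+T$ is unitary on $L^2(\Sp)$. It is \emph{$\eps$-isotropic} if $T=\tau F$, where $\tau\in\C$ and
\begin{equation}\label{eq:iso}
0<|\tau|\le\eps,\qquad |F(\theta,\omega)-1|\le e^{\eps(|\theta|+|\omega|)}-1\quad\text{on }Q\times Q.
\end{equation}
\end{definition}

Every $T_k$ is admissible, by \eqref{eq:A}, \eqref{eq:T} and \eqref{eq:sym}. If $T$ is admissible, then so is $\overline T(\theta,\omega):=\overline{T(\bar\theta,\bar\omega)}$.

\begin{lmm}\label{lem:low}
If zero is regular, then $A(k;k\theta,k\omega)\to a$ as $k\to0$ in $\overline{\C_+}$, for $\theta,\omega\in\Sp$. If $H$ is non-degenerate, then $T_k$ is $Ck$-isotropic for small $k>0$, with $C$ independent of $k$.
\end{lmm}

\begin{proof}
By \eqref{eq:A}, $A=\mathcal B_k(e_{-\xi},e_{\xi'})$ for a bounded bilinear form $\mathcal B_k$ on $C^1(\{|x|\le R+1\})$. We claim that $\mathcal B_k$ is norm continuous at $k=0$. For a potential this holds because $\sG_k$ is continuous and $1+V\sG_0$ is invertible. If $V\ge0$, replace the region outside a large sphere by its Dirichlet-to-Neumann map. This map is continuous at $k=0$, and the resulting problem is coercive at $k=0$. This proves the claim.

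Now $\mathcal B_0(1,1)=a$. With $s=|\xi|+|\xi'|$ we have $|A-\mathcal B_k(1,1)|\le Cse^{Cs}$ for small $k$. If $a\ne0$, take $F=A/\mathcal B_k(1,1)$ and use $Cse^{Cs}\le e^{2Cs}-1$.
\end{proof}

\section{Recovering the phase at a fixed energy}\label{sec:phase}

In this section $C$ and the constants in $O(\cdot)$ depend only on $n$.

\begin{thm}\label{thm:phase}
There is $\eps_0>0$, depending only on $n$, with the following property. Let $T_1,T_2$ be admissible, with $|T_1|=|T_2|$ on $\Sp\times\Sp$, and let $T_1$ be $\eps$-isotropic with $\eps\le\eps_0$. After possibly replacing $T_2$ by $\overline{T_2}$, there is a real continuous function $\chi$ such that
\begin{equation}\label{eq:conj}
T_2(\theta,\omega)=e^{i\chi(\theta)}T_1(\theta,\omega)e^{-i\chi(\omega)}\qquad\text{on }\Sp\times\Sp .
\end{equation}
Moreover, for some $c\in\R^n$,
\begin{equation}\label{eq:almost}
\chi(\theta)-\chi(\omega)=c\cdot(\theta-\omega)+O(\eps^2).
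\end{equation}
The error in \eqref{eq:almost} vanishes if $T_2/T_1$ has no zeros or poles on $Q\times Q$.
\end{thm}

Unitarity says that
\begin{equation}\label{eq:unitary}
T_j(\theta,\omega)+\overline{T_j(\omega,\theta)}=-B_j(\theta,\omega),\qquad
B_j(\theta,\omega)=\int_\Sp T_j(\theta,\theta')\overline{T_j(\omega,\theta')}\,d\theta' .
\end{equation}
Fix $\theta_0\in\Sp$. By \eqref{eq:unitary}, the numbers $T_1(\theta_0,\theta_0)$ and $T_2(\theta_0,\theta_0)$ have the same real part. They also have the same modulus. After possibly replacing $T_2$ by $\overline{T_2}$, they are equal.

For small $\eps$ the kernel $T_1$ has no zeros on $\Sp\times\Sp$, and this space is simply connected. Hence $T_2=e^{i\phi}T_1$ with $\phi$ real and continuous, and $\phi(\theta_0,\theta_0)=0$.

\subsection{The phase is almost linear}

\begin{lmm}\label{lem:hadamard}
There is $c\in\R^n$ with $\phi=c\cdot(\theta-\omega)+O(\eps^2)$. The error vanishes if $T_2/T_1$ has no zeros or poles on $Q\times Q$.
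\end{lmm}

\begin{proof}
For orthonormal vectors $v_1,v_2$, the curve
\[
\theta(z)=\tfrac12(z+z^{-1})v_1+\tfrac1{2i}(z-z^{-1})v_2,\qquad z\in\C\setminus\{0\},
\]
lies in $Q$ and traces a great circle for $|z|=1$. Consider curves $(\theta(z),\omega(z))$ in which each component is either of this form or a constant in $\Sp$. Along such a curve we regard $T_j$ and $F$ as functions of $z$.

Let $N(r)$ be the number of zeros of $F$ in $1/r\le|z|\le r$, and let $m(r)$ be the mean of $\log|F|$ over $|z|=r$. Jensen's formula and \eqref{eq:iso} give
\[
\int_1^rN(r')\,\frac{dr'}{r'}=m(r)+m(1/r)-2m(1)\le C\eps r .
\]
Thus $N(r)\le C\eps r$, and in particular $N(r)=0$ for $r<1/(C\eps)$. The zeros $z_l$ of $F$ therefore satisfy
\begin{equation}\label{eq:zeros}
\sum_l\min(|z_l|,|z_l|^{-1})^2\le C\eps^2 .
\end{equation}
Equality of the moduli on $|z|=1$ gives $T_2(z)\overline{T_2(1/\bar z)}=T_1(z)\overline{T_1(1/\bar z)}$. So the zeros of $T_2$ are among the $z_l$ and the $1/\bar z_l$, counted with multiplicity.

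Both $T_j$ have exponential type at $0$ and at $\infty$. Hadamard's factorization theorem gives, with $E(w)=(1-w)e^w$,
\[
\frac{T_2(z)}{T_1(z)}=z^d\,e^{b_0+b_1z+b_{-1}/z}\prod_{|w|>1}E(z/w)^{\pm1}\prod_{|w|<1}E(w/z)^{\pm1},
\]
where $w$ runs over the zeros and poles of the quotient. On $|z|=1$ the logarithm of the two products is $O(\eps^2)$, by \eqref{eq:zeros}. Also $d=0$, because $\phi$ is single valued. Hence on each of our circles $\phi$ is within $C\eps^2$ of a trigonometric polynomial of degree one.

Suppose that a function $\psi$ on $\Sp$ is within $\delta$ of an affine function on every great circle. Then its even part has oscillation at most $2\delta$. Its odd part, extended homogeneously of degree one, satisfies
\[
|\psi_{\rm odd}(x+y)-\psi_{\rm odd}(x)-\psi_{\rm odd}(y)|\le2\delta(|x|+|y|).
\]
Expanding $\theta$ in a basis, we see that $\psi$ is within $C\delta$ of one affine function on all of $\Sp$.

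Apply this in each variable. The orthogonal projection of $\phi$ onto the functions that are affine in each variable has the form
\[
\phi_0+c\cdot\theta+c'\cdot\omega+\theta\cdot L\omega,
\]
and it differs from $\phi$ by $O(\eps^2)$. Now let both variables move, on the circles given by $v_1,v_2$ and by $v_3,\pm v_4$. The second harmonic of $\phi$ gives $v_1\cdot Lv_3\mp v_2\cdot Lv_4=O(\eps^2)$, so $L=O(\eps^2)$.

By reciprocity, $\phi(\theta,\omega)-\phi(-\omega,-\theta)$ takes values in $2\pi\mathbb Z$. It vanishes at $\omega=-\theta$, hence everywhere, and so $c'=-c$. Finally $\phi(\theta_0,\theta_0)=0$ gives $\phi_0=O(\eps^2)$. If the quotient has no zeros or poles, then the products are empty and all errors are zero.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:phase}}

Adding a function $\chi(\theta)-\chi(\omega)$ to $\phi$ preserves \eqref{eq:unitary}. We first subtract $c\cdot(\theta-\omega)$, so that $\phi=O(\eps^2)$. Write $\phi=\phi^s+\phi^a$, with $\phi^s$ symmetric and $\phi^a$ antisymmetric in $(\theta,\omega)$. We then subtract $\chi_0(\theta)-\chi_0(\omega)$, where $\chi_0(\theta)=\int\phi^a(\theta,\omega)\,d\omega$. After this,
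\begin{equation}\label{eq:normal}
\int_\Sp\phi^a(\theta,\omega)\,d\omega=0,\qquad \sigma:=\sup|\phi^s|\le C\eps^2,\qquad \mu:=\sup|\phi^a|\le C\eps^2 .
\end{equation}
It remains to show that $\sigma=\mu=0$.

Put $p=T_1(\theta,\omega)$ and $q=\overline{T_1(\omega,\theta)}$. The two equations \eqref{eq:unitary} read
\[
p+q=-B_1,\qquad pe^{i\phi^s}+qe^{-i\phi^s}=-e^{-i\phi^a}B_2 .
\]
Subtracting them gives
\begin{equation}\label{eq:diff}
i(p-q)\sin\phi^s+B_1(1-\cos\phi^s)=B_1-e^{-i\phi^a}B_2 .
\end{equation}
On the diagonal, \eqref{eq:unitary} shows that $\Re\tau=O(\eps|\tau|)$. Hence
\[
i(p-q)=\pm2|\tau|(1+O(\eps)),\qquad B_1=O(|\tau|^2).
\]
Let $\Theta=\phi(\theta,\theta')-\phi(\omega,\theta')-\phi^a(\theta,\omega)$. Then \eqref{eq:normal} gives
\[
B_1-e^{-i\phi^a}B_2=|\tau|^2\int_\Sp(1+O(\eps))(1-e^{i\Theta})\,d\theta'
=|\tau|^2\big(i\phi^a(\theta,\omega)+O(\sigma+\eps\mu)\big).
\]
Thus \eqref{eq:diff} becomes
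\begin{equation}\label{eq:key}
\pm2(1+O(\eps))\sin\phi^s=|\tau|\big(i\phi^a+O(\sigma+\eps\mu)\big).
\end{equation}
Taking absolute values gives $\sigma\le C|\tau|(\mu+\sigma)$, so $\sigma\le C|\tau|\mu$. Taking imaginary parts gives
\[
|\tau|\mu\le C\eps\sigma+C|\tau|(\sigma+\eps\mu)\le C\eps|\tau|\mu .
\]
For small $\eps$ this forces $\mu=0$, and then $\sigma=0$. This proves \eqref{eq:conj}. The remaining assertions are those of Lemma~\ref{lem:hadamard}. \qed

\section{Determining the potential by the cross section}\label{sec:potential}

\subsection{Conjugate amplitudes}

\begin{lmm}\label{lem:triple}
Let $V_1,V_2$ be potentials. Suppose that
\begin{equation}\label{eq:triple}
\widehat V_j(sv)\,\widehat V_j(s'v)\,\widehat V_j(-(s+s')v)
\end{equation}
is independent of $j$, for all $v\in\Sp$ and $s,s'\in\R$. Then $V_2$ is a translate of $V_1$.
\end{lmm}

\begin{proof}
If $V_1=0$, then $V_2=0$ by analyticity. Otherwise let $p_m$ be the lowest nonzero homogeneous term in the Taylor series of $\widehat V_1$, and let $p_m(v)\ne0$. The meromorphic function $r(s)=\widehat V_2(sv)/\widehat V_1(sv)$ satisfies
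\[
r(s)r(s')r(-s-s')=1 .
\]
Choosing $s'$ generically shows that $r$ has no zeros or poles. It then follows that $r(0)^3=1$ and that $r/r(0)$ is multiplicative. Since $r(-s)=\overline{r(s)}$ for real $s$, we get $r(s)=e^{-isc(v)}$ with $c(v)$ real.

Comparing the Taylor terms of degree $m+1$ shows that $c$ is a rational function, homogeneous of degree one, whose denominator divides $p_m$. By analytic continuation, $\widehat V_2=e^{-ic}\,\widehat V_1$ on $\C^n\setminus\{p_m=0\}$. If $c$ were not a polynomial, it would have a pole on a generic complex line. Then $\widehat V_2/\widehat V_1$ would have an essential singularity on that line, which is impossible. So $c$ is linear.
\end{proof}

For a kernel $A$ we write $[A]=A(\xi_1,\xi_2)A(\xi_2,\xi_3)A(\xi_3,\xi_1)$. This product is unchanged when $A$ is replaced by $b(\xi)A(\xi,\xi')b(\xi')^{-1}$.

\begin{prop}\label{prop:rigid}
Let $k\ge0$ and let $V_1,V_2$ be potentials. If $k=0$, assume that zero is regular for both. Let $U\subset Q_k$ be as in Lemma~\ref{lem:division}, and suppose that for some $b:U\to\C\setminus\{0\}$,
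\begin{equation}\label{eq:b}
A_2(k;\xi,\xi')=b(\xi)A_1(k;\xi,\xi')b(\xi')^{-1},\qquad \xi,\xi'\in U .
\end{equation}
Then $V_2$ is a translate of $V_1$.
\end{prop}

\begin{proof}
Let the ball $B$ contain both supports. Let $G'$ be a fundamental solution of $\Delta-k^2$ near $\overline{B-B}$, with convolution operator $\sG'$ on $L^2(B)$. If both $1+V_j\sG'$ are invertible, define $A'_j$ by \eqref{eq:LS} with $\sG'$ in place of $\sG_k$. We claim that $A_1',A_2'$ also satisfy \eqref{eq:b}.

Suppose first that $G'-G_k=\sum_lc_le_{\xi_l}$ is a finite sum with $\xi_l\in U$. Let $\mathbf C=\operatorname{diag}(c_l)$ and $\mathbf A_j=(A_j(\xi_l,\xi_{l'}))$. Since $\sG'-\sG_k$ has finite rank, $1+\mathbf A_j\mathbf C$ is invertible, and
\[
A'_j(\xi,\xi')=A_j(\xi,\xi')-\sum_{l,l'}A_j(\xi,\xi_l)\big[\mathbf C(1+\mathbf A_j\mathbf C)^{-1}\big]_{ll'}A_j(\xi_{l'},\xi').
\]
The matrix $\operatorname{diag}(b(\xi_l))$ commutes with $\mathbf C$, so the claim holds in this case. In general, Lemma~\ref{lem:division}(2) approximates $G'-G_k$ uniformly by such sums. Invertibility is an open condition, so the claim follows in the limit.

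Hence $[A'_1]=[A'_2]$ on $U^3$, and by analytic continuation on $Q_k^3$.

Fix orthonormal vectors $v_1,v_2,v_3$. For $s\in\R$ and large $\lambda$, put
\[
\xi(s)=sv_1+\sqrt{\lambda^2+k^2-s^2}\,v_2+i\lambda v_3\in Q_k,\qquad \varrho=\xi(0).
\]
The operator $\Delta+2\varrho\cdot D$ has a fundamental solution $\gamma_\varrho$ near $\overline{B-B}$ whose convolution operator has norm $O(1/\lambda)$ on $L^2(B)$ \cite{Hahner,SU}. Take $G'=e_\varrho\gamma_\varrho$, and conjugate the operator in \eqref{eq:LS} by $e_\varrho$. Since $\xi(s)-\varrho\to sv_1$, we obtain
\[
A'_j(\xi(s),\xi(s'))\longrightarrow\widehat V_j((s-s')v_1)\qquad\text{as }\lambda\to\infty .
\]
So the products \eqref{eq:triple} agree, and Lemma~\ref{lem:triple} applies.
\end{proof}

\subsection{Excluding complex conjugation}

By \eqref{eq:T}, replacing $T_k$ by $\overline{T_k}$ replaces $A$ by $-\overline A$ at real momenta.

\begin{prop}\label{prop:noconj}
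Let $V_1,V_2$ be potentials. Suppose that for all small $k>0$ and all real momenta in $Q_k$,
\begin{equation}\label{eq:anti}
A_2(k;\xi,\xi)=-\overline{A_1(k;\xi,\xi)},\qquad [A_2]=-\overline{[A_1]} .
\end{equation}
Then $V_1=0$.
\end{prop}

\begin{proof}
By analyticity, \eqref{eq:anti} holds for all $k>0$. As $k\to\infty$ we have $A_j=\widehat V_j(\xi-\xi')+O(1/k)$. Using the momenta $sv_1+\sqrt{k^2-s^2}\,v_2$ and Lemma~\ref{lem:triple}, we find that $V_2$ is a translate of $-V_1(-x)$.

Write $V=V_1$. The forward amplitude is invariant under translations and, by reciprocity, under $x\mapsto-x$. So $\Re(A_V+A_{-V})(k;\xi,\xi)=0$. The odd terms of the Born series cancel in this sum, and we are left with
\begin{equation}\label{eq:born}
\Re\langle\sG_kVe_\xi,Ve_\xi\rangle=O(k^{-3}),\qquad \xi\in k\Sp .
\end{equation}
The left side is the limit as $\delta\downarrow0$ of
\[
(2\pi)^{-n}\int|\widehat V(\eta)|^2\,\Re\frac{1}{|\eta|^2+2\eta\cdot\xi-i\delta}\,d\eta .
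\]
We average over $\xi\in k\Sp$. The cosine of the angle between $\xi$ and $\eta$ has a density $w(s)$ proportional to $(1-s^2)^{(n-3)/2}$ on $(-1,1)$, and zero elsewhere. This density is even and nonincreasing in $|s|$. With $h=|\eta|/2k$ and $\delta'=\delta/(2k|\eta|)$, the average of the last factor is
\[
\frac1{2k|\eta|}\int_0^\infty\big(w(s-h)-w(s+h)\big)\frac{s\,ds}{s^2+\delta'^2}\ \ge\ 0 .
\]
If $|\eta|\le k$, then $w(s-h)-w(s+h)$ is supported in $s\le3/2$, and its integral over $s>0$ is $\int_{-h}^hw\geq h/C$. So the limit of this average as $\delta\downarrow0$ is at least $1/(Ck^2)$. Fatou's lemma and \eqref{eq:born} give
\[
\int_{|\eta|\le k}|\widehat V(\eta)|^2\,d\eta=O(1/k).
\]
Hence $V=0$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:potential}}

By Lemma~\ref{lem:low}, Theorem~\ref{thm:phase} applies for $k<k_0$, with $k_0$ depending only on $V_1$. So if the cross sections agree at such a $k$, then either $T^{(2)}_k$ or $\overline{T^{(2)}_k}$ has the form $e^{i\chi}T^{(1)}_ke^{-i\chi}$. Since $\Im T_k^{(1)}(\theta,\theta)\neq0$, the sign in part (2) tells us which case occurs.

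In the first case $V_2$ is a translate of $V_1$, by Proposition~\ref{prop:rigid}. Any two potentials in the second case have amplitudes related as in \eqref{eq:b}, so they are translates of one another. This proves (2).

In part (1) the cross sections agree for all $k>0$. If the first case occurs for some $k<k_0$, we are done. Otherwise \eqref{eq:anti} holds for all $k<k_0$. Then $V_1=0$ by Proposition~\ref{prop:noconj}, which contradicts $a\ne0$. \qed

\subsection{The proof of Theorem~\ref{thm:three}}

If $a=0$, the kernel need not be isotropic at low energy. We expand instead in powers of $k$ at fixed complex momenta.

Let $n=3$, so that $\sG_k$ is entire in $k$. Then $A_j$ is meromorphic on the irreducible variety $X=\{(k,\xi,\xi'):\xi,\xi'\in Q_k\}$. For functions $p,q$ on $X$ we set
\begin{gather*}
\iota p(k;\xi,\xi')=p(k;-\xi,-\xi'),\qquad p^\#(k;\xi,\xi')=p(-k;-\xi,-\xi'),\\
(p\star q)(k;\xi,\xi')=\int_\Sp p(k;\xi,k\theta)\,q(-k;k\theta,\xi')\,d\theta .
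\end{gather*}
Write $p=p^{\rm e}+kp^{\rm o}$, with $p^{\rm e}$ and $p^{\rm o}$ even in $k$. Let $p^0$ be the restriction of $p$ to $k=0$, that is, to the irreducible variety $Q_0\times Q_0$.

By \eqref{eq:sym}, $A_j^\#=\overline{A_j}$ at real points. Analytic continuation of our hypothesis and of unitarity gives $A_1A_1^\#=A_2A_2^\#$ and
\begin{equation}\label{eq:star}
p^{\rm o}=-\tfrac{i\kappa_3}2\,p\star p\qquad\text{for }p=A_j\text{ and for }p=-A_j^\# .
\end{equation}

We first check that zero is regular for $V_2$. If it is not, then $(1+V_2\sG_k)^{-1}V_2$ has a pole at $k=0$. Its leading coefficient is a symmetric operator of finite rank, with range in $\ker(1+V_2\sG_0)$. If $\varpi\ne0$ lies in this kernel, then $G_0*\varpi$ is a nonzero solution of $H_2u=0$. By unique continuation it does not have compact support, so $\widehat\varpi\not\equiv0$ on $Q_0$ by Lemma~\ref{lem:division}. Thus $A_2$, and hence $A_2A_2^\#$, has a pole along $k=0$. This is impossible, since $A_1A_1^\#$ has none.

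For $p$ holomorphic near $k=0$ and satisfying reciprocity and \eqref{eq:star}, put
\[
\alpha_p(\xi)=p^0(\xi,0),\qquad \Gamma_p=\alpha_p(\xi)\alpha_p(-\xi'),\qquad y_p=p^0/\Gamma_p,
\]
where the last definition requires $\alpha_p\not\equiv0$. Then $(p^{\rm o})^0=-\frac{i\kappa_3}2\Gamma_p$. The function $\alpha_{A_1}$ is the restriction of $\widehat{V_1u_0}$ to $Q_0$. It is not identically zero, by our hypothesis on $u_0$ and Lemma~\ref{lem:division}.

Suppose that $p,q$ are two such functions with $pp^\#=qq^\#$. The even and odd parts of this identity give, at $k=0$,
\[
p^0\,\iota p^0=q^0\,\iota q^0,\qquad \Gamma_p\,\iota p^0-p^0\,\iota\Gamma_p=\Gamma_q\,\iota q^0-q^0\,\iota\Gamma_q .
\]
Setting $\xi'=0$ in the first equation gives $\alpha_p(\xi)\alpha_p(-\xi)=\alpha_q(\xi)\alpha_q(-\xi)$, and so $\Gamma_p\,\iota\Gamma_p=\Gamma_q\,\iota\Gamma_q$. It follows that the pairs $\{y_p,-\iota y_p\}$ and $\{y_q,-\iota y_q\}$ have the same sum and the same product. Therefore $y_q=y_p$ or $y_q=-\iota y_p$. In the first case
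\begin{equation}\label{eq:zeroconj}
q^0=b(\xi)\,p^0\,b(\xi')^{-1},\qquad b=\alpha_q/\alpha_p,\qquad b(\xi)b(-\xi)=1 .
\end{equation}

If $y_{A_2}=y_{A_1}$, the theorem follows from \eqref{eq:zeroconj} and Proposition~\ref{prop:rigid} with $k=0$. Otherwise $y_{A_2}=-\iota y_{A_1}\ne y_{A_1}$. In this case we take $p=-A_1^\#$ and $q=A_2$, so that
\begin{equation}\label{eq:nondeg}
y_q=y_p,\qquad y_p+\iota y_p\not\equiv0 .
\end{equation}

\begin{lmm}\label{lem:formal}
Assume \eqref{eq:nondeg}. For every $m\ge1$ there is an odd holomorphic germ $\beta$ at $0\in\C^3$ such that $q-e^{\beta(\xi)-\beta(\xi')}p$ is divisible by $k^m$, as a germ at the origin of $X$.
\end{lmm}

\begin{proof}
Multiplication by $e^{\beta(\xi)-\beta(\xi')}$, with $\beta$ odd, preserves reciprocity, \eqref{eq:star}, $pp^\#$ and $y_p$. So we may modify $p$ in this way as we go.

Fix a small generic $\xi'\in Q_0$. Then $p^0(\cdot,\xi')$ and $q^0(\cdot,\xi')$ do not vanish at $\xi=0$. By \eqref{eq:zeroconj}, $b$ is therefore holomorphic and nonzero at $0$. Hence $b=\pm e^\beta$ on $Q_0$, with $\beta$ odd. This proves the case $m=1$.

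Suppose now that $q=p+k^m\psi$ with $m\geq1$. By \eqref{eq:star}, $q^{\rm o}-p^{\rm o}$ is divisible by $k^m$. If $m$ is odd, this difference equals $k^{m-1}\psi^{\rm e}$. So $\psi^0=0$, and we may pass to $m+1$.

Let $m$ be even. On $Q_0\times Q_0$ put
\[
\phi=\psi^0/p^0,\qquad \beta_m=\psi^0(\cdot,0)/\alpha_p,\qquad p_1=(p^{\rm o})^0,\qquad \psi_1=(\psi^{\rm o})^0 .
\]
Since $2m\ge m+2$, the identity $qq^\#=pp^\#$ shows that $\psi p^\#+p\psi^\#$ is divisible by $k^2$. Its even and odd parts give
\begin{equation}\label{eq:lin}
\psi^0\,\iota p^0+p^0\,\iota\psi^0=0,\qquad
\psi_1\,\iota p^0-\psi^0\,\iota p_1+p_1\,\iota\psi^0-p^0\,\iota\psi_1=0 .
\end{equation}
By the first equation, $\iota\phi=-\phi$ and $\beta_m$ is odd. Next, \eqref{eq:star} and reciprocity give
\[
\psi_1=-\tfrac{i\kappa_3}2\big(\psi^0(\xi,0)\,p^0(0,\xi')+p^0(\xi,0)\,\psi^0(0,\xi')\big)=\big(\beta_m(\xi)-\beta_m(\xi')\big)\,p_1 .
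\]
The second equation in \eqref{eq:lin} thus becomes
\[
\big(\beta_m(\xi)-\beta_m(\xi')-\phi\big)\big(p_1\,\iota p^0+p^0\,\iota p_1\big)=0 .
\]
The last factor is not identically zero, by \eqref{eq:nondeg}. Hence $\psi^0=(\beta_m(\xi)-\beta_m(\xi'))\,p^0$.

Fixing a generic $\xi'$ as before shows that $\beta_m$ is holomorphic at $0$. Extend it to an odd germ on $\C^3$. Modifying $p$ with $\beta=(\xi\cdot\xi)^{m/2}\beta_m$ makes $q-p$ divisible by $k^{m+1}$.
\end{proof}

Fix real directions. By Lemma~\ref{lem:formal}, the two sides of each equation in \eqref{eq:anti} agree to infinite order at $k=0$. They are analytic there, so \eqref{eq:anti} holds. Proposition~\ref{prop:noconj} gives $V_1=0$, contrary to the hypothesis on $u_0$. This completes the proof of Theorem~\ref{thm:three}. \qed

\section{Determining the obstacle by the cross section}\label{sec:obstacle}

For an obstacle we have $A=\widehat\varpi(\xi)$ with $\varpi=\partial_\nu u_{\xi'}\,\delta_{\partial\Omega}$, where $\nu$ is the normal pointing out of $\Omega$. Moreover $G_k*\varpi=e_{\xi'}$ on $\overline\Omega$. We first make Lemma~\ref{lem:low} uniform in the shape.

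\begin{lmm}\label{lem:uniform}
If $\Omega$ is contained in the unit ball and $k\le 1/C$, then $T_k$ is $Ck$-isotropic. Here $C$ depends only on $n$.
\end{lmm}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of $H^{-1}$ distributions supported on $\partial\Omega$, with inner product $\int(G_0*\varpi)\overline{\varpi'}$. Convolution with $G_k-G_0$ has norm $O(k)$ from $H^{-1}$ to $H^1$ on a fixed ball. So the form $\int(G_k*\varpi)\overline{\varpi'}$ is given on $\mathcal H$ by an operator $1+O(k)$, uniformly in $\Omega$.

For a smooth function $f$, let $\varpi_f\in\mathcal H$ satisfy $G_0*\varpi_f=f$ on $\partial\Omega$. Then $\|\varpi_1\|^2=a$ is the capacity of $\Omega$, and $a\le C$. In general, $\|\varpi_f\|^2$ is the least Dirichlet integral of an extension of $f|_{\partial\Omega}$. One extension is the product of $f$, the equilibrium potential $G_0*\varpi_1$, and a fixed cut-off supported in $\{|x|<2\}$. With Hardy's inequality this gives
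\[
\|\varpi_f\|\le C\sqrt a\,\|f\|_{C^1(|x|\le2)} .
\]
Now $A=\big((1+O(k))\varpi_{e_{\xi'}},\varpi_{e_{\bar\xi}}\big)_{\mathcal H}$. With $s=|\xi|+|\xi'|\ge2k$ we obtain $|A-a|\le Ca\,se^{Cs}$. Take $F=A/a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstacle}]
By analyticity in $k$, it is enough to prove the first assertion. After a translation and a dilation, Lemma~\ref{lem:uniform} shows that Theorem~\ref{thm:phase} applies.

We first exclude complex conjugation. For $f\in L^2(\Sp)$ let $v=\int e_{k\omega}f(\omega)\,d\omega$. Let $\Lambda_k$ be the outgoing exterior Dirichlet-to-Neumann map of an obstacle $\Omega$. Regarding $A$ as an operator on $L^2(\Sp)$, we have
\[
\langle Af,f\rangle=\int_\Omega\big(|\nabla v|^2-k^2|v|^2\big)-\int_{\partial\Omega}\bar v\,\Lambda_kv .
\]
Here $-\Lambda_0\ge0$, and $\Lambda_k-\Lambda_0$ is compact from $H^{1/2}$ to $H^{-1/2}$. So the real part is at least $\|v\|^2_{H^1(\Omega)}$ minus a compact form. The map $f\mapsto v|_\Omega$ is injective. Hence, for every obstacle and every $k>0$, the form $\Re\langle Af,f\rangle$ is positive definite on a subspace of finite codimension.

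If $A_2=-e^{i\chi}\,\overline{A_1}\,e^{-i\chi}$, then the form of $A_2$ would also be negative definite on a subspace of finite codimension. This is impossible, so \eqref{eq:conj} holds for $T_j=T_k^{(j)}$.

Next, $T_j(\theta,\cdot)$ does not vanish identically on $\Sp$ for any $\theta\in Q$. If it did, reciprocity, Rellich's lemma and unique continuation would give $u_{-k\theta}=e_{-k\theta}$ outside $\Omega_j$. This contradicts the Dirichlet condition.

Consider the formula
\[
b(\theta)=e^{i\chi(\omega)}\,T_2(\theta,\omega)/T_1(\theta,\omega),\qquad \omega\in\Sp .
\]
By \eqref{eq:conj} and analytic continuation, the right side does not depend on $\omega$. Near any $\theta\in Q$ we can choose $\omega$ so that neither $T_j(\theta,\omega)$ vanishes. So $b$ is a holomorphic extension of $e^{i\chi}$ to $Q$ without zeros, and $T_2/T_1=b(\theta)/b(\omega)$.

By the last assertion of Theorem~\ref{thm:phase}, $T_2=e^{ic\cdot(\theta-\omega)}T_1$. Thus $\Omega_2$ and a translate of $\Omega_1$ have the same amplitude at $k$ for all directions. They coincide by Schiffer's theorem \cite[Theorem~5.1]{CK}, whose proof is the same in every dimension.
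\end{proof}

\section{Determining the metric and the potential by the cross section}\label{sec:curved}

In this section we write $A_j(k;\theta,\omega)$ for $A_j(k;k\theta,k\omega)$, with $\theta,\omega\in\Sp$. Since $V_j\ge0$, this function is holomorphic in $\C_+$. By Lemma~\ref{lem:low} it is continuous on $\overline{\C_+}$.

\subsection{Some preliminaries}

We will use the following result of the boundary control method.

\begin{thm}[\cite{KK}, {\cite[Chapter~4]{KKL}}]\label{thm:BC}
Let $(N_j,g_j)$, $j=1,2$, be compact connected Riemannian manifolds with a common boundary component $\Sigma$, on which the induced metrics agree. Let $V_j$ be smooth and real. Consider the Dirichlet-to-Neumann maps of $\Delta_{g_j}+V_j-E$ on $\Sigma$, with zero data on the rest of the boundary. If they agree as meromorphic functions of $E$, then there is an isometry $N_1\to N_2$ that is the identity on $\Sigma$ and carries $V_1$ to $V_2$.
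\end{thm}

The references use the boundary spectral data on $\Sigma$. These are given by the poles and residues of the Dirichlet-to-Neumann map.

Condition \eqref{eq:shortcut} enters only through the next lemma.

\begin{lmm}\label{lem:energy}
Under the hypotheses of Theorem~\ref{thm:curved}, let $k\in\C_+$ and $\omega\in\Sp$. Then neither $A_1(k;\cdot,\omega)$ nor $A_1(k;\omega,\cdot)$ vanishes identically on $\Sp$.
\end{lmm}

\begin{proof}
By reciprocity it suffices to treat the first function. Suppose that it vanishes. By Rellich's lemma, $u=u_{k\omega}$ equals $e^{ik\omega\cdot x}$ in the Euclidean region.

By \eqref{eq:shortcut}, the function $\omega\cdot x$ on the Euclidean region is $1$-Lipschitz for $d_{g_1}$. It therefore has a real $1$-Lipschitz extension $\ell$ to $M_1$. Write $u=e^{ik\ell}\mu$. Then $\mu=1$ in the Euclidean region, and $\mu=0$ on $\partial M_1$.

Multiply $(H_1-k^2)u=0$ by $e^{-ik\ell}\bar\mu$, and integrate by parts over the part of $M_1$ inside a large sphere. The boundary term is a multiple of $\int_\Sp\omega\cdot\theta\,d\theta=0$. We obtain
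\[
I_0+2kI_1-k^2I_2=0,
\]
where
\[
I_0=\int\big(|d\mu|^2+V_1|\mu|^2\big),\qquad I_1=\int\Im\big(\bar\mu\,\langle d\ell,d\mu\rangle\big),\qquad I_2=\int(1-|d\ell|^2)|\mu|^2 .
\]
Here $I_1$ is real and $I_0,I_2\ge0$. Dividing by $k$ and taking the imaginary part gives
\[
(\Im k)\big(|k|^{-2}I_0+I_2\big)=0 .
\]
So $I_0=0$. Hence $\mu\equiv1$, which forces $V_1=0$ and $\partial M_1=\emptyset$. This contradicts the hypothesis.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:curved}}

The cross sections agree for all $k>0$. The scattering lengths satisfy $a_1>0$, $a_2\ge0$ and $|a_1|=|a_2|$, so $a_1=a_2$. For small $k>0$, Theorem~\ref{thm:phase} therefore gives \eqref{eq:conj}, without complex conjugation, for some function $\chi_k$.

The function $\Phi(k;\theta,\omega)=A_2/A_1$ is meromorphic in $k$. By analytic continuation from small $k>0$,
\begin{equation}\label{eq:cocycle}
\Phi(k;\theta,\omega)\,\Phi(k;\omega,\theta')=\Phi(k;\theta,\theta'),\qquad \Phi(k;\theta,\theta)=1 .
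\end{equation}

\emph{Step 1: $\Phi$ has no zeros or poles.} Fix $\theta,\omega\in\Sp$ and $k_*\in\C_+$. By Lemma~\ref{lem:energy} and real analyticity in the directions, there is $\theta'$ such that $A_1(k_*;\cdot,\cdot)$ is nonzero at the four pairs
\[
(\theta,\theta'),\quad(\theta',\theta),\quad(\omega,\theta'),\quad(\theta',\omega).
\]
For these pairs $\Phi$ is holomorphic at $k_*$. By \eqref{eq:cocycle}, so are $\Phi(\cdot;\theta,\omega)$ and its reciprocal.

On $\R\setminus\{0\}$ we have $|\Phi|=1$, where for $k<0$ we use \eqref{eq:sym}. So there are no zeros or poles there either. Finally $\Phi\to1$ as $k\to0$. Hence $h=\log|\Phi(\cdot;\theta,\omega)|$ extends by odd reflection to a harmonic function on $\C$.

\emph{Step 2: $\Phi$ is the factor of a translation.} For $k\in\C_+$ we have $\|\mathcal R_j(k)\|\le(|k|\Im k)^{-1}$. By \eqref{eq:A}, for large $C$ and $N$ the functions
\[
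F_j(k)=k(k+i)^{-N}e^{iCk}A_j(k;\theta,\omega)
\]
satisfy $|F_j|\le C(1+1/\Im k)$ on $\C_+$. So $\log^+|F_j|$ is integrable against $|k+i|^{-4}$ times area measure. This measure is a multiple of the area measure of the unit disc under the Cayley map.

In the disc, $\log|F_j|$ is subharmonic and not identically $-\infty$. Its circular means are nondecreasing, so it is integrable as well. Therefore $h=\log|F_2|-\log|F_1|$ is integrable over $\C$ against $(1+|k|)^{-4}$.

The mean value property now gives $h=o(|k|^2)$. So $h$ is a multiple of $\Im k$, and
\[
\Phi(k;\theta,\omega)=e^{ik\,c(\theta,\omega)}
\]
with $c$ real. The function $c=-i\partial_k\Phi/\Phi$ is continuous in $(\theta,\omega)$ and vanishes on the diagonal. Hence $k\,c(\theta,\omega)=\chi_k(\theta)-\chi_k(\omega)$ for small $k>0$.

We apply \eqref{eq:almost} with $\eps=Ck$ and divide by $k$. This shows that $c$ is within $O(k)$ of the finite-dimensional space of functions $c'\cdot(\theta-\omega)$. Letting $k\to0$, we see that $c$ belongs to this space. After translating the Euclidean coordinates of $M_2$ and enlarging $R$, we have $A_1=A_2$ for all $k\in\overline{\C_+}$.

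\emph{Step 3: the interior.} Let $\Sigma=\{|x|=R+2\}$, and let $N_j$ be the compact part of $M_j$ bounded by $\Sigma$. Fix $k\in\C_+$. By Lemma~\ref{lem:division}(1), the solutions $u_{k\omega}$ of the two scatterers agree near $\Sigma$.

Their traces span a dense subspace of $H^{1/2}(\Sigma)$. To see this, let $f\in H^{-1/2}(\Sigma)$ annihilate all of them. By the symmetry of the resolvent, $w=\mathcal R_1(k)(f\delta_\Sigma)$ has zero far field. So $w$ vanishes outside $\Sigma$, and it solves the homogeneous Dirichlet problem in $N_1$. Since $k^2\notin[0,\infty)$, we get $w=0$, and hence $f=0$.

Thus the Dirichlet-to-Neumann maps on $\Sigma$ agree at $E=k^2$ for all $k\in\C_+$. Theorem~\ref{thm:BC} gives an isometry $N_1\to N_2$ carrying $V_1$ to $V_2$. It fixes $\Sigma$, so it is the identity near $\Sigma$. We extend it by the identity outside $\Sigma$. In the original coordinates this is the required map $\Psi$. \qed

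\end{document}
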